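\documentclass{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cost}{cost}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Lower Bounds on the Bayesian Risk under Memory Constraints:\\ Decision Trees, DNFs and Juntas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to a factor $n^{o(1)}$, the memory needed to learn decision trees, DNF formulas and juntas on $n$ variables from one pass over polynomially many uniform, noiseless examples. For trees and DNFs of size $s=n^{\Theta(1)}$ the answer is $ns$ bits, the cost of storing a whole training set. For juntas on $d=\Theta(\log n)$ variables it is $n2^{d/2}+2^d$ bits. The lower bounds persist for $n^{o(\log n)}$ examples, and this range is optimal for depth-$O(\log n)$ trees and for juntas. Earlier bounds that allow any polynomial number of examples were within logarithmic factors of the size of one example plus the size of the target. The method changes measure to a stream with random labels and uses H\"older's inequality to reduce a bounded-memory estimator to a short list of selected examples. The Bayesian risk is then controlled by a small-ball probability given that list.
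\end{abstract}

\tableofcontents

\section{Introduction}
In this work we study the estimation of a Boolean function from a stream of labelled examples, when the estimator keeps only $M$ bits between examples. A decision tree with $s$ leaves on $n$ variables is described by $O(s\log n)$ bits. It can be learned by storing about $s$ examples, which takes about $ns$ bits. Can an estimator with polynomially many examples do with memory close to $n+s$? The same question arises for DNFs and juntas. Lyu, Tal, Wu and Yang~\cite[Section 1]{LTWY} point to the polynomial gaps that remain for these three classes. We close the three gaps for one-pass estimators. With $s=2^d=n^{\Theta(1)}$, and ignoring factors $n^{o(1)}$, the situation is as follows.

\begin{center}
\begin{tabular}{lccc}
\toprule
Class & Earlier lower bound & Storing a training set & Optimal memory\\
\midrule
Trees or DNFs of size $s$ & $n+s$ & $ns$ & $ns$\\
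$d$-juntas & $n+2^d$ & $n2^d$ & $n2^{d/2}+2^d$\\
\bottomrule
\end{tabular}
\end{center}

For instance, linear-size trees need $n^{2-o(1)}$ bits, whereas $(\log n)$-juntas need $n^{3/2\pm o(1)}$.

We state our general bound in the small-ball form used by Esposito, Vandenbroucque and Gastpar~\cite{EVG}. They read the risk as a pairing of a function with a measure, and move to a measure under which the estimate is independent of the parameter. The move is paid for by H\"older's inequality, with an order that can be chosen to suit the problem. Two quantities then remain:
\begin{enumerate}
\item an information measure, which is the price of the change of measure;
\item a small-ball probability.
\end{enumerate}
Bounding the first by the information in the whole stream would ignore the memory constraint. Our proof changes measure locally, on short lists of examples, with a H\"older exponent close to $n$. This shows that every example which keeps influencing the estimate costs close to $n$ bits of memory.

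\subsection{Overview of the document}
The rest of the paper has three sections, followed by the proofs:
\begin{itemize}
\item Section~\ref{sec:prelim}, Preliminaries, collects the inequalities that we use;
\item Section~\ref{sec:main}, Main Results, gives a general lower bound on the risk of bounded-memory estimators (Theorem~\ref{thm:general});
\item Section~\ref{sec:examples}, Examples of application, applies it to:
\begin{itemize}
\item decision trees and DNFs (Theorem~\ref{thm:trees});
\item juntas (Theorem~\ref{thm:juntas}).
\end{itemize}
Corollary~\ref{cor:tight} matches both with upper bounds.
\end{itemize}

\subsection{Related Work}
The study of learning under memory constraints goes back to Shamir~\cite{Shamir} and to Steinhardt, Valiant and Wager~\cite{SVW}. Raz~\cite{Raz16} proved that learning parities takes quadratic memory or exponentially many examples. Kol, Raz and Tal~\cite{KRT} treated sparse parities, and deduced that linear-size trees and DNFs and logarithmic juntas take superlinear memory or superpolynomially many examples. Building on~\cite{Raz17}, Garg, Raz and Tal~\cite{GRT} showed that parities of $d\le n^{0.9}$ variables take $\Omega(nd^{0.99})$ bits or $d^{\Omega(d)}$ examples. For trees of size $s$ this gives $\Omega(n(\log s)^{0.99})$ bits. Their extractor method extends to noisy labels~\cite{GKLR} and to a constant number of passes~\cite{LTWY}. Appendix~\ref{app:comparison} explains why the theorem of~\cite{GRT} stops at nearly linear bounds for our classes.

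Brown, Bun and Smith~\cite{BBS} obtained bounds of the form ``dimension times description length'' for certain natural classes. For description length $k$ and $T$ examples their bound is $nk^2/T$ up to logarithms, so it fades as the stream grows. Gonen, Lovett and Moshkovitz~\cite{GLM} related bounded-memory learning to the statistical query dimension. We know of no earlier bound for our three classes that exceeds $n+s$ by a polynomial factor for every polynomial $T$.

Several ingredients are borrowed. Comparison with a randomly labelled stream appears in~\cite{GKR}. Hiding a parity in a small tree goes back at least to~\cite{BFJKMR}. Lemma~\ref{lem:dense} is a variant of the density-restoring argument of~\cite{GLMWZ}, which is also used for presampling in cryptography~\cite{CDGS}. The birthday bound behind our junta algorithm is known from sample-based junta testing~\cite{BHK}.

\subsection{Problem Setting}\label{sec:setting}
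Logarithms are in base $2$. Let $\W$ be a finite parameter space with prior $\Pm_W$, and let each $w\in\W$ define a function $f_w:\{\pm1\}^n\to\{\pm1\}$. The examples are $Z_t=(X_t,Y_t)$ for $1\le t\le T$. The $X_t$ are independent, uniform and independent of $W$, and $Y_t=f_W(X_t)$.

An \emph{$M$-bit estimator} has states $V_t\in\{0,1\}^M$. The state $V_0$ is fixed, and $V_t=u_t(V_{t-1},Z_t)$ for arbitrary maps $u_t$. Each final state $v$ names an arbitrary hypothesis $h_v:\{\pm1\}^n\to\{\pm1\}$. Computation is not restricted, and $h_v$ need not belong to the class. With the loss $\ell(w,h)=\Pr_X(h(X)\ne f_w(X))$, the Bayesian risk is
\[
R_B(M,T)=\inf\E\,\ell(W,h_{V_T}),
\]
where the infimum is over $M$-bit estimators. Randomisation cannot lower this risk, since the best random seed can be fixed. Guessing has risk $1/2$.

\section{Preliminaries}\label{sec:prelim}
We write $\mu(f)$ for the integral of $f$ under $\mu$. Norms $\|\cdot\|_p$ are taken under the uniform measure. For a set $A$ of indices, $x^A$ denotes the coordinatewise product of the vectors $x_t$, $t\in A$. For a set $S$ of coordinates, $x_S$ is the restriction of $x$ to $S$, and $\chi_S(x)$ is the product of its entries.

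\subsection{Information Measures and Functional Inequalities}
Let $\nu$ be uniform on a finite set, let $p>1$, and let $\alpha=p/(p-1)$. R\'enyi's divergence is $D_\alpha(\mu\|\nu)=p\log\|d\mu/d\nu\|_\alpha$. H\"older's inequality gives the change of measure used in~\cite{EVG}:
\begin{equation}\label{eq:holder}
\mu(|f|)\le 2^{D_\alpha(\mu\|\nu)/p}\,\|f\|_p\le\Big\|\frac{d\mu}{d\nu}\Big\|_\infty^{1/p}\|f\|_p .
\end{equation}
We bound the last factor by hypercontractivity.

\begin{lemma}[{\cite[Theorem 9.21]{OD}}]\label{lem:hyper}
If $f$ is a polynomial of degree at most $k$ in independent uniform signs and $p\ge2$, then $\|f\|_p\le(p-1)^{k/2}\|f\|_2$.
\end{lemma}

\subsection{Dense Restrictions}
For a set $B\subseteq[m]\times[n]$ of matrix entries, let $B_t\subseteq[n]$ be its part in row $t$. Given an integer $2\le\kappa\le n$, put $\cost(B)=\sum_t\min\{|B_t|,\kappa\}$.

\begin{lemma}\label{lem:dense}
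Let $0<\theta\le1$, and let $\mathcal A\subseteq\{\pm1\}^{m\times n}$ have uniform measure greater than $2^{-\theta\kappa m}$. There are a probability measure $\mu$ supported in $\mathcal A$ and a set $K$ of entries, all constant under $\mu$, such that:
\begin{enumerate}
\item $F=\{t:K_t=[n]\}$ is a proper subset of $[m]$, and $|K_t|<\kappa$ for $t\notin F$;
\item for every set $B$ of entries, their joint law under $\mu$ has density at most $2^{|B\cap K|+\theta\cost(B)}$ with respect to the uniform law.
\end{enumerate}
Moreover, if $f$ depends only on the rows in $I\subseteq[m]\setminus F$, then
\begin{equation}\label{eq:local}
\mu(|f|)\le4^{|I|}\,\|f\|_\kappa .
\end{equation}
\end{lemma}
The proof is given in Appendix~\ref{app:dense}.

\section{Main Results: Lower Bounds on the Risk}\label{sec:main}
Let $\Q$ be the measure under which the $Z_t$ are independent and uniform on $\{\pm1\}^n\times\{\pm1\}$. Given $W=w$, a tuple of examples $z_J=(x_t,y_t)_{t\in J}$ has density
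\[
\Lambda_{z_J}(w)=\prod_{t\in J}\big(1+y_tf_w(x_t)\big)
\]
with respect to $\Q$. We truncate this likelihood at the parameters about which the tuple is unusually informative.

\begin{definition}
A \emph{truncation scheme} consists of:
\begin{itemize}
\item a family of \emph{regular} tuples, which contains the empty tuple and is closed under taking subtuples;
\item sets $\G(z_J)\subseteq\W$ of \emph{admissible} parameters, with $\G(\emptyset)=\W$ and $\G(z_J)\subseteq\G(z_F)$ for $F\subseteq J$.
\end{itemize}
Put $\bar\Lambda_{z_J}=\Lambda_{z_J}\one_{\G(z_J)}$. For $\varphi:\W\to[0,1]$, put $\pair{\varphi}{z_J}=\Pm_W(\varphi\bar\Lambda_{z_J})$.
\end{definition}

\begin{definition}
Fix an integer $m\ge1$ and $\delta>0$. A tuple $z_{[m]}$ is \emph{$\varphi$-irreducible} if it is regular and
\[
\pair{\varphi}{z_{[m]}}>\pair{\varphi}{z_F}+\delta\qquad\text{for every }F\subsetneq[m].
\]
The \emph{selected small-ball probability} is
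\[
L_W^{(m)}(\rho)=\max_h\ \max_{z_F\text{ regular},\ |F|<m}\ \pair{\one\{\ell(\cdot,h)<\rho\}}{z_F}.
\]
\end{definition}
For $m=1$ this is the usual small-ball probability.

\begin{theorem}\label{thm:general}
In the setting of Section~\ref{sec:setting}, suppose that a truncation scheme satisfies the following.
\begin{enumerate}
\item[(A1)] $\Q(Z_{[T]}\text{ is not regular})\le\delta$.
\item[(A2)] If $z_J$ is regular, $|J|\le m$ and $F\subseteq J$, then $\Pm_W(\bar\Lambda_{z_F})\le\gamma$ and $\Pm_W(\bar\Lambda_{z_F}\one_{\G(z_J)^c})\le\delta$.
\item[(A3)] For every $\varphi:\W\to[0,1]$, one has $\Q(Z_{[m]}\text{ is $\varphi$-irreducible})\le2^{-\Delta}$.
\end{enumerate}
If $M\le\Delta-(m+1)\log T-\log(1/\delta)$, then for every $\rho>0$
\begin{equation}\label{eq:general}
R_B(M,T)\ge\rho\Big(1-L_W^{(m)}(\rho)-(3T+4\gamma)\delta\Big).
\end{equation}
\end{theorem}
The proof is given in Appendix~\ref{app:general}. Two features matter for the applications:
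\begin{itemize}
\item No hypothesis mentions the estimator. Conditions (A2) and (A3) concern the explicit likelihood of at most $m$ examples, so we never need to analyse the posterior given a memory state.
\item The proof maintains a list of fewer than $m$ examples and shortens it whenever it fills up. The memory enters only through a union bound over the functions $\varphi$ for which shortening must be possible.
\end{itemize}

\section{Examples of application}\label{sec:examples}
Throughout this section, $n,d,T$ are positive integers such that
\begin{equation}\label{eq:range}
T\ge2^d,\qquad \lambda:=\big\lceil10\,(d\log T)^{1/3}\big\rceil\le\tfrac1{20}\min\{d,\log n\}.
\end{equation}
The constants have not been optimised. If $d=\Theta(\log n)$, then $\lambda=O((\log n)^{2/3})$ for polynomial $T$, and $\lambda=o(\log n)$ for $T=n^{o(\log n)}$.

Fix $d$ disjoint blocks of $b=\lfloor n/d\rfloor$ coordinates. The first $r=d-\lambda$ are \emph{address blocks}, and the other $\lambda$ are \emph{parity blocks}. An \emph{address} $R$ contains one coordinate from each address block. A \emph{parity set} $S$ contains one coordinate from each parity block. We call $x_R\in\{\pm1\}^r$ the \emph{cell} of $x$. There are $N=2^r$ cells.

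\subsection{Decision Trees and DNFs}
\begin{example}\label{ex:tree}
Let $W=(R,(S_c)_{c\in\{\pm1\}^r})$ consist of an address and one parity set per cell, all uniform and independent. Put
\[
f_W(x)=\chi_{S_{x_R}}(x).
\]
This is a decision tree of depth $d$ with $s=2^d$ leaves, and hence a DNF with at most $s$ terms.
\end{example}Storing $O(s\log s\log n)$ examples achieves error $1/4$ on every $s$-term DNF (details in Appendix~\ref{app:upper}). Little of this memory can be saved.

\begin{theorem}\label{thm:trees}
Assume \eqref{eq:range}. In Example~\ref{ex:tree}, if $M\le n\,2^{d-5\lambda}$, then $R_B(M,T)\ge\frac12-\frac1T$.
\end{theorem}
The intuition is as follows. A few examples from one cell would reveal its parity set. Without knowing $R$, however, the estimator cannot tell which examples share a cell, so it must keep nearly one example per cell.

\begin{remark}[Sparse networks]
The indicator of a leaf is a ReLU unit with $d$ non-zero weights. So $f_W$ is a one-hidden-layer network with $O(s\log s)$ non-zero weights. For $s=n^{\Theta(1)}$, every one-pass method that learns it from polynomially many examples needs $(ns)^{1-o(1)}$ bits of state. This is about the size of a fully connected network of the same width.
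\end{remark}

\subsection{Juntas}
\begin{example}\label{ex:junta}
Let $W=(R,S,g)$ consist of an address, a parity set and a table $g:\{\pm1\}^r\to\{\pm1\}$, all uniform and independent. Put
\[
f_W(x)=g(x_R)\chi_S(x).
\]
This function depends on at most $d$ variables.
\end{example}
Here a whole training set is not needed. Collisions among $O(2^{d/2}d\log n)$ stored examples identify a suitable set of $d$ variables, and the table can then be filled from fresh examples (details in Appendix~\ref{app:upper}). The square root is optimal.

\begin{theorem}\label{thm:juntas}
Assume \eqref{eq:range}. In Example~\ref{ex:junta}, if $M\le n\,2^{d/2-8\lambda}$, then $R_B(M,T)\ge\frac12-\frac1T$.
\end{theorem}
Theorems~\ref{thm:trees} and~\ref{thm:juntas} are proved in Appendices~\ref{app:param}--\ref{app:conclude}.

\subsection{The Optimal Memory}
For a class of functions, let $M^\star(T)$ be the least $M$ for which some $M$-bit estimator, possibly randomised, has expected error at most $1/4$ on every member after $T$ examples.

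\begin{corollary}\label{cor:tight}
Let $n\to\infty$, $d=\Theta(\log n)$, $s=2^d$, and $s\log^3n\le T\le n^{o(\log n)}$.
\begin{enumerate}
\item For trees of depth $d$, for trees with $s$ leaves, and for DNFs with $s$ terms,
\[M^\star(T)=ns\cdot n^{\pm o(1)}.\]
\item For $d$-juntas,
\[M^\star(T)=\big(n2^{d/2}+2^d\big)\cdot n^{\pm o(1)}.\]
\end{enumerate}
Moreover, for every fixed $\varepsilon>0$, reducing the memory below these values by a factor $n^\varepsilon$ requires $n^{\Omega(\log n)}$ examples.
\end{corollary}
The proof is given in Appendix~\ref{app:upper}.

\begin{remark}[Scope]\label{rem:scope}
The order $\log n$ in the last exponent is optimal for depth-$d$ trees and $d$-juntas. Both can be learned with $n^{O(d)}$ examples and $O(2^d\log n)$ bits (Appendix~\ref{app:upper}). We do not determine the $n^{o(1)}$ factors, and we do not treat several passes over the same examples.
\end{remark}

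\appendix
\section{Comparison with similar approaches}\label{app:comparison}
The theorem of~\cite{GRT} concerns the matrix $(f_w(x))_{x,w}$. It gives a memory bound $\Omega(kk')$ when every submatrix with a $2^{-k}$ fraction of the rows and a $2^{-k'}$ fraction of the columns is nearly balanced.

In any family of depth-$d$ trees, a fraction $n^{-O(d)}$ of the members share a labelled leaf. These members and the inputs reaching that leaf form a constant submatrix with at least a $2^{-d}$ fraction of the rows. Hence $k\le d$ or $k'=O(d\log n)$. Since also $k\le n$ and $k'=O(2^d\log n)$, the product $kk'$ is $O((n+2^d)d\log n)$.

The obstacle is that a few bits about the tree can already predict many labels, while stored examples may carry far more bits and predict nothing. A bound on the total information held by the estimator cannot separate these two situations. Theorem~\ref{thm:general} separates them by tracking the form of the information.

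\section{Proofs for Sections~\ref{sec:prelim} and~\ref{sec:main}}
\subsection{Proof of Lemma~\ref{lem:dense}}\label{app:dense}
\begin{proof}
Let $X$ be uniform on $\mathcal A$. Choose a set $K$ of entries and an assignment $\xi$ to them that maximise
\[
2^{|K|-\theta\cost(K)}\Pr(X_K=\xi).
\]
Among the maximisers, take one with $|K|$ largest. Let $\mu$ be the law of $X$ given $X_K=\xi$.

The empty set shows that the maximum is at least $1$. Also $2^{|K|}\Pr(X_K=\xi)<2^{\theta\kappa m}$, by the assumption on $\mathcal A$. So $\cost(K)<\kappa m$, and some row has $|K_t|<\kappa$. If $\kappa\le|K_t|<n$ for some $t$, we can fix one more entry of that row at its more likely value. This leaves the cost unchanged and does not decrease the objective, which contradicts the choice of $K$. This proves part 1.

For part 2, put $B'=B\setminus K$. Maximality gives, for every assignment $\xi'$ to $B'$,
\[
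2^{|B'|}\mu(X_{B'}=\xi')\le2^{\theta(\cost(K\cup B')-\cost(K))}\le2^{\theta\cost(B)}.
\]
Each entry of $B\cap K$ contributes a further factor $2$ to the density.

By parts 1 and 2, the rows in $I$ have joint density at most $2^{2\kappa|I|}$. Now \eqref{eq:holder} with $p=\kappa$ gives \eqref{eq:local}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}\label{app:general}
\begin{proof}
Fix an estimator. Let $\varphi_{t,v}(w)$ be the probability that it ends with loss less than $\rho$ when it is started in state $v$ at time $t$ and receives examples labelled by $f_w$. These functions take values in $[0,1]$, and
\begin{equation}\label{eq:backward}
\varphi_{t,v}(w)=\E_{Z\sim\Q}\big[\Lambda_Z(w)\,\varphi_{t+1,u_{t+1}(v,Z)}(w)\big].
\end{equation}

From now on, run the estimator on a stream drawn from $\Q$. Let $E_t$ be the event that $Z_{[t]}$ is regular and none of its $m$-subtuples is $\varphi_{t',v}$-irreducible for any $1\le t'\le T$ and any $v$. The event $E_t$ is determined by $Z_{[t]}$. These events decrease with $t$, and $E_0$ is certain. By (A1), (A3) and the bound on $M$,
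\begin{equation}\label{eq:bad}
\Q(E_T^c)\le\delta+T\,2^M\,T^m\,2^{-\Delta}\le2\delta .
\end{equation}

On $E_t$ we define a list $J_t\subseteq[t]$ with $|J_t|<m$, as a function of $Z_{[t]}$. Put $J_0=\emptyset$. On $E_{t+1}$, let $J'=J_t\cup\{t+1\}$. If $|J'|<m$, take $J_{t+1}=J'$. Otherwise $Z_{J'}$ is regular and not irreducible, so we can choose $J_{t+1}\subsetneq J'$ with
\[
\pair{\varphi_{t+1,V_{t+1}}}{Z_{J'}}\le\pair{\varphi_{t+1,V_{t+1}}}{Z_{J_{t+1}}}+\delta .
\]
Define
\[
G_t=\one_{E_t}\pair{\varphi_{t,V_t}}{Z_{J_t}},\qquad
U_t=\one_{E_t}\,\Pm_W\big(\varphi_{t+1,V_{t+1}}\bar\Lambda_{Z_{J_t}}\Lambda_{Z_{t+1}}\big).
\]
Averaging over $Z_{t+1}$ and using \eqref{eq:backward} gives $\Q(U_t)=\Q(G_t)$. Since $\Lambda_{Z_{t+1}}\le2$, the first part of (A2) gives $U_t\le2\gamma$. On $E_{t+1}$, the second part gives
\[
U_t\le\pair{\varphi_{t+1,V_{t+1}}}{Z_{J'}}+2\delta\le G_{t+1}+3\delta .
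\]
Therefore
\[
\Q(G_t)\le\Q(G_{t+1})+3\delta+2\gamma\,\Q(E_t\setminus E_{t+1}).
\]
Sum over $t$, and use \eqref{eq:bad} together with $G_T\le L_W^{(m)}(\rho)$. This yields
\[
G_0\le L_W^{(m)}(\rho)+(3T+4\gamma)\delta .
\]
Finally, $G_0=\Pm_W(\varphi_{0,V_0})$ is the probability, under the true law, that the loss is less than $\rho$. Markov's inequality gives \eqref{eq:general}.
\end{proof}

\section{Computations for Section~\ref{sec:examples}}
\subsection{Choice of the parameters}\label{app:param}
Put $\tau=\log T$ and
\[
j=\Big\lceil\frac{10\tau}{\lambda}\Big\rceil,\qquad \gamma=2^{j+1},\qquad \delta=T^{-4},\qquad \kappa=\lfloor b\,2^{-2\lambda}\rfloor,\qquad \theta=\frac\lambda r,\qquad \Delta=\theta\kappa m,
\]
where
\[
m=2^{r-\lambda}\ \text{ for trees},\qquad m=2^{\lfloor r/2\rfloor-4\lambda}\ \text{ for juntas}.
\]
Condition \eqref{eq:range} gives $20\lambda\le d\le\tau$ and $1000\,d\tau\le\lambda^3$. In particular $\lambda\ge4\cdot10^5$ and $j\le11\tau/\lambda$. The following consequences will be used without further comment:
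\begin{equation}\label{eq:params}
d\le\tau\le\frac{\lambda^2}{20000},\qquad dj\le\frac{\lambda^2}{90},\qquad j\le\lambda,\qquad 2^{-\lambda j}\le T^{-10},\qquad \gamma\le T,\qquad b\ge2^{19\lambda}.
\end{equation}

\subsection{The truncation scheme}
Call $z_J$ \emph{regular} if, for every non-empty $A\subseteq J$ with $|A|\le2j$, the mean of the entries of $x^A$ over each block has absolute value at most $2^{-\lambda}$. Under $\Q$ the vector $X^A$ is uniform. By Hoeffding's inequality, $Z_{[T]}$ fails to be regular with probability at most
\[
2d\,T^{2j}\exp\big(-b\,2^{-2\lambda}/2\big)\le\delta .
\]
This proves (A1).

Admissibility depends only on the address. We call $R$ \emph{admissible} for $z_J$ if:
\begin{itemize}
\item for trees, each cell contains at most $j$ of the examples;
\item for juntas, the examples occupy at least $|J|-j$ cells.
\end{itemize}
Both properties pass to subtuples.

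\begin{lemma}\label{lem:collision}
If $z_J$ is regular and $|J|\le m$, then $R$ is inadmissible with probability at most $T^{-8}$.
\end{lemma}
\begin{proof}
Fix a forest with $j$ edges on the vertex set $J$. In a given address block, consider the coordinates $i$ at which $x_{t,i}=x_{t',i}$ for every edge $tt'$. Their fraction is the mean over $i$ of
\[
\prod_{\text{edges }tt'}\frac{1+x_{t,i}x_{t',i}}2 .
\]
Expand the product. A non-empty set of edges contributes the mean of $x^A$, where $A$ is its set of odd-degree vertices. Since the graph is a forest, $1\le|A|\le2j$. By regularity, the fraction is at most $2^{-j}+2^{-\lambda}\le2^{1-j}$. The coordinates of $R$ are independent. So, with probability at most $N^{1-j}$, the two endpoints of every edge share a cell.

For trees, an inadmissible $R$ puts some $j+1$ examples in one cell. This has probability at most
\[
m^{j+1}N^{1-j}\le N^22^{-\lambda j}\le T^{-8}.
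\]
For juntas, an inadmissible $R$ satisfies all the equalities of some forest with $j$ edges. This has probability at most
\[
m^{2j}N^{1-j}\le N2^{-8\lambda j}\le T^{-8}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:marginal}
Let $z_F$ be regular with $|F|\le m$, and let $W\sim\Pm_W$. For trees and every set $C$ of cells,
\[
\E\big[\bar\Lambda_{z_F}(W)\mid R,(S_c)_{c\in C}\big]\le2^{j|C|+1}.
\]
For juntas, $\E[\bar\Lambda_{z_F}(W)\mid R,S]\le2^j$.
\end{lemma}
\begin{proof}
We may assume that $R$ is admissible for $z_F$.

For trees, the likelihood given $R$ is a product of independent factors, one per occupied cell. Each factor is at most $2^j$. For a non-empty set $A$ of examples in one cell, $\E_S\chi_S(x^A)$ is a product of $\lambda$ block means, so its absolute value is at most $2^{-\lambda^2}$. Expanding a factor therefore shows that its mean is at most $1+2^{j-\lambda^2}$. The cells outside $C$ thus contribute at most $(1+2^{j-\lambda^2})^m\le2$.

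For juntas, a cell containing $e\ge1$ examples contributes at most $2^{e-1}$ after averaging over its entry of $g$. The numbers $e-1$ sum to at most $j$.
\end{proof}

In both examples $\E[\bar\Lambda_{z_F}(W)\mid R]\le\gamma$. Since $\gamma T^{-8}\le\delta$, Lemma~\ref{lem:collision} now gives (A2).

\subsection{The small-ball probability}
Fix a hypothesis $h$, and put $\hat h_{R,c}(S)=\E[h(X)\chi_S(X)\mid X_R=c]$. There are $b^\lambda$ parity sets, and their characters are orthonormal given $X_R=c$. Bessel's inequality and Cauchy--Schwarz give $\E_S|\hat h_{R,c}(S)|\le b^{-\lambda/2}$. With $S_c=S$ in the junta case, one has
\[
|1-2\ell(W,h)|\le\frac1N\sum_c|\hat h_{R,c}(S_c)|.
\]
Applying Lemma~\ref{lem:marginal} to one cell at a time gives $\pair{|1-2\ell(\cdot,h)|}{z_F}\le\gamma b^{-\lambda/2}$. For $\rho=\frac12-\frac1{2T}$, Markov's inequality then yields
\begin{equation}\label{eq:smallball}
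L_W^{(m)}(\rho)\le T\gamma\,b^{-\lambda/2}\le\delta .
\end{equation}

\subsection{Condition (A3) for decision trees}
Suppose that, for some $\varphi$, the irreducible tuples have measure greater than $2^{-\Delta}$. By averaging, we can fix the labels and all entries outside the parity blocks so that the conditional measure still exceeds $2^{-\Delta}$. Apply Lemma~\ref{lem:dense} to the remaining $m\times\lambda b$ matrices, obtaining $\mu$ and $F\subsetneq[m]$.

On the support of $\mu$, the tuple $z_F$ is constant and regular. The set $\G=\G(z_{[m]})$ is constant too, because the address entries are fixed. Use $\G\subseteq\G(z_F)$ and expand the likelihood of the examples outside $F$:
\begin{equation}\label{eq:expandtree}
\pair{\varphi}{z_{[m]}}-\pair{\varphi}{z_F}\le\sum_{\emptyset\ne I\subseteq[m]\setminus F}|D_I|,\qquad
D_I=\E\Big[\varphi(W)\one_\G(W)\Lambda_{z_F}(W)\prod_{t\in I}f_W(x_t)\Big].
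\end{equation}
Here $D_I$ is a function of the parity entries of the rows in $I$.

Fix $I$ and an address $R$ that is admissible for $z_{[m]}$. Let $C$ be the set of cells occupied by $I$, let $I_c$ be the part of $I$ in cell $c$, and put $q=|C|$. Admissibility gives $q\ge\lceil|I|/j\rceil$. Given $R$, the expectation defining $D_I$ equals
\begin{equation}\label{eq:poly}
b^{-\lambda q}\sum_{(S_c)_{c\in C}}\psi\big((S_c)_{c\in C}\big)\prod_{c\in C}\chi_{S_c}(x^{I_c}),
\end{equation}
where $0\le\psi\le2^{jq+1}$ by Lemma~\ref{lem:marginal}.

Under the uniform measure, the parity entries of the $q$ vectors $x^{I_c}$ are independent uniform signs. In these variables, \eqref{eq:poly} has degree $\lambda q$, and its $b^{\lambda q}$ monomials are distinct. Its $2$-norm is therefore at most $2^{jq+1}b^{-\lambda q/2}$. By Lemma~\ref{lem:hyper}, its $\kappa$-norm is at most
\[
2^{jq+1}(\kappa/b)^{\lambda q/2}\le2^{jq+1-\lambda^2q}\le2^{-\lambda^2q/2}.
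\]
Average over $R$ by Minkowski's inequality, and then change measure by \eqref{eq:local}:
\[
\mu(|D_I|)\le4^{|I|}\,2^{-(\lambda^2/2)\lceil|I|/j\rceil}.
\]
There are at most $m^i$ sets $I$ of size $i$, and $(4m)^i\le2^{-i}2^{dj\lceil i/j\rceil}$. So the $\mu$-average of the sum in \eqref{eq:expandtree} is at most
\[
\sum_{i\ge1}2^{-i}\,2^{(dj-\lambda^2/2)\lceil i/j\rceil}\le2^{-\lambda^2/4}\le\delta .
\]
But irreducibility says that the difference in \eqref{eq:expandtree} exceeds $\delta$ on the whole support of $\mu$. This contradiction proves (A3).

\subsection{Condition (A3) for juntas}
All cells now share one parity set, so the previous argument gives no decay in $|I|$. For large $I$ the decay will come from the table $g$.

Suppose again that the irreducible tuples have measure greater than $2^{-\Delta}$. Fix the labels so that this remains true conditionally. Apply Lemma~\ref{lem:dense} to the full $m\times n$ matrices, obtaining $\mu$, $K$ and $F\subsetneq[m]$.

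Call $R$ \emph{fresh} if $|R\cap K_t|<\lambda$ for every $t\notin F$. For such a row $t$, the coordinates of $R$ fall in $K_t$ independently, each with probability at most $\kappa/b$. Hence
\[
\Pr(R\text{ is not fresh})\le m\,r^\lambda(\kappa/b)^\lambda\le2^{d-\lambda^2}.
\]
By Lemma~\ref{lem:marginal}, the addresses that are not fresh contribute at most $\gamma2^{d-\lambda^2}$ to $\pair{\varphi}{z_{[m]}}$. For the fresh ones, use $\bar\Lambda_{z_{[m]}}\le\bar\Lambda_{z_F}\Lambda_{z_{[m]\setminus F}}$ and expand. On the support of $\mu$ this gives
\begin{equation}\label{eq:expandjunta}
\pair{\varphi}{z_{[m]}}-\pair{\varphi}{z_F}\le\gamma2^{d-\lambda^2}+\sum_{\emptyset\ne I\subseteq[m]\setminus F}|D_I|,
\end{equation}
where now
\begin{align*}
D_I&=\E_{R,S}\Big[\chi_S(x^I)\,H_{R,S}\big(((x_t)_R)_{t\in I}\big)\Big],\\
H_{R,S}\big((c_t)_{t\in I}\big)&=\one\{R\text{ fresh}\}\ \E_g\Big[\varphi(R,S,g)\,\bar\Lambda_{z_F}(R,S,g)\prod_{t\in I}g(c_t)\Big].
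\end{align*}
Lemma~\ref{lem:marginal} gives $|H_{R,S}|\le\gamma$.

\subsubsection{Sets with $|I|\le j$}
With the address entries fixed, $D_I$ is a polynomial of degree $\lambda$ in the parity entries of $x^I$. It has $b^\lambda$ coefficients, each at most $\gamma b^{-\lambda}$ in absolute value. Lemma~\ref{lem:hyper} bounds its $\kappa$-norm by $\gamma(\kappa/b)^{\lambda/2}\le\gamma2^{-\lambda^2}$. This holds for every value of the address entries, so it also bounds $\|D_I\|_\kappa$. By \eqref{eq:local},
\begin{equation}\label{eq:low}
\sum_{1\le|I|\le j}\mu(|D_I|)\le\gamma2^{-\lambda^2}\sum_{i=1}^j(4m)^i\le\gamma\,2^{dj-\lambda^2}.
\end{equation}

\subsubsection{Sets with $|I|=i>j$}
Fix $S$ and a fresh $R$. Apply part 2 of Lemma~\ref{lem:dense} to the entries $I\times R$. Under $\mu$, the cells $((x_t)_R)_{t\in I}$ have joint density at most
\begin{equation}\label{eq:celldensity}
2^{\lambda i+\theta ri}=2^{2\lambda i}.
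\end{equation}
We claim that, for independent uniform cells $c=(c_t)_{t\in I}$,
\begin{equation}\label{eq:table}
\E_c|H_{R,S}(c)|\le\gamma\big(3\sqrt{i/N}\big)^i .
\end{equation}

If $\bar\Lambda_{z_F}(R,S,\cdot)$ vanishes identically, there is nothing to prove. Otherwise it is a constant, at most $\gamma$, times the density of a random table $g'$. This table has prescribed values on the at most $m$ cells occupied by $F$, and independent uniform values elsewhere. Let $\sigma(c)$ be the sign of $H_{R,S}(c)$, and let $c'$ be an independent copy of $c$. Since $0\le\varphi\le1$, Cauchy--Schwarz gives
\[
\E_c|H_{R,S}(c)|\le\gamma\,\E_{g'}\Big|\E_c\,\sigma(c)\prod_{t\in I}g'(c_t)\Big|
\le\gamma\Big(\E_{c,c'}\Big|\E_{g'}\prod_{t\in I}g'(c_t)g'(c'_t)\Big|\Big)^{1/2}.
\]
Let $g''$ be $g'$ with all prescribed values replaced by $+1$. This replacement preserves the absolute value of the inner expectation and makes that expectation non-negative. The last expression therefore equals
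\[
\gamma\Big\|\frac1N\sum_{a\in\{\pm1\}^r}g''(a)\Big\|_{2i}^{\,i}.
\]
By Lemma~\ref{lem:hyper} in degree one, the norm is at most $(m+\sqrt{2iN})/N$. Since $m\le\sqrt N$, this is at most $3\sqrt{i/N}$, which proves \eqref{eq:table}.

Now combine \eqref{eq:celldensity} and \eqref{eq:table} with $\binom mi\le(em/i)^i$ and $m\le2^{-4\lambda}\sqrt N$:
\begin{equation}\label{eq:high}
\sum_{|I|>j}\mu(|D_I|)\le\gamma\sum_{i>j}\Big(\frac{3e\,2^{2\lambda}m}{\sqrt{iN}}\Big)^i\le\gamma\sum_{i>j}2^{-\lambda i}\le\gamma2^{-\lambda j}.
\end{equation}

By \eqref{eq:low}, \eqref{eq:high} and \eqref{eq:params}, the $\mu$-average of the right-hand side of \eqref{eq:expandjunta} is at most
\[
\gamma\big(2^{d-\lambda^2}+2^{dj-\lambda^2}+2^{-\lambda j}\big)\le3T^{-9}\le\delta .
\]
This contradicts irreducibility and proves (A3).

\subsection{Proof of Theorems~\ref{thm:trees} and~\ref{thm:juntas}}\label{app:conclude}
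\begin{proof}
For trees $m=2^{d-2\lambda}$, and for juntas $m\ge2^{d/2-5\lambda}$. In both theorems the hypothesis thus implies $M\le mn2^{-3\lambda}$. On the other hand,
\[
\Delta\ge\frac{\kappa m}{d}\ge\frac{mn\,2^{-2\lambda}}{4d^2}\ge2mn\,2^{-3\lambda}\ge M+(m+5)\tau .
\]
The last step uses $n2^{-3\lambda}\ge2^{17\lambda}\ge6\tau$. Conditions (A1)--(A3) have been verified, so Theorem~\ref{thm:general} applies. With \eqref{eq:smallball} and $\gamma\le T$, it gives
\[
R_B(M,T)\ge\Big(\frac12-\frac1{2T}\Big)\big(1-8T^{-3}\big)\ge\frac12-\frac1T.\qedhere
\]
\end{proof}

\subsection{Upper bounds and proof of Corollary~\ref{cor:tight}}\label{app:upper}
\subsubsection{DNFs and decision trees}
Delete from an $s$-term DNF every term with more than $\log s+4$ literals. This changes its value with probability at most $1/16$. There are $(2n+1)^{O(s\log s)}$ DNFs with $s$ terms of at most that width. By Hoeffding's inequality and a union bound, minimising the empirical error over them on $O(s\log s\log n)$ stored examples gives expected error at most $1/4$. The memory is $O(ns\log s\log n)$. Trees with at most $s$ leaves are a special case.

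\subsubsection{Juntas}
Fix a $d$-junta $f$. For a set $A$ of $d$ coordinates and $c\in\{\pm1\}^d$, let $p_c\le1/2$ be the probability of the minority label given $X_A=c$. Call $A$ \emph{poor} if the mean of the $p_c$ exceeds $1/20$. Two examples \emph{conflict} on $A$ if they agree on $A$ and have different labels.

If $A$ is poor, a given pair conflicts with probability at least $2^{-d}/20$. In a batch of $\lceil2^{d/2}\rceil+1$ examples, the number of conflicting pairs therefore has mean at least $1/40$. This number is at most the number of pairs that agree on $A$. The latter is a sum of pairwise independent indicators with total mean $O(1)$, so its second moment is $O(1)$. By Cauchy--Schwarz, a batch contains a conflict with probability bounded below by a positive constant.

Store $O(d\log n)$ batches. With probability at least $19/20$, each of the at most $n^d$ poor sets has a conflict. Choose a set $A$ with no conflict; one exists because $f$ is a junta. Then read $3\cdot2^d$ fresh examples, and record the first label seen for each value of $X_A$. The expected error is at most $1/20+2/20+e^{-3}<1/4$. The memory is $O(n2^{d/2}d\log n+2^d)$.

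\subsubsection{Proof of Corollary~\ref{cor:tight}}
\begin{proof}
For large $n$, both estimators above use at most $s\log^3n$ examples. This gives the upper bounds.

If $T\le n^{o(\log n)}$, then $\lambda=o(\log n)$ and \eqref{eq:range} holds for large $n$. Theorems~\ref{thm:trees} and~\ref{thm:juntas} give the lower bounds $ns\cdot n^{-o(1)}$ and $n2^{d/2}\cdot n^{-o(1)}$.

The term $2^d$ follows by counting hypotheses. In Example~\ref{ex:junta},
\[
1-2\ell(W,h)=\frac1N\sum_cg(c)\hat h_{R,c}(S).
\]
Given $R$ and $S$, this is centred and sub-Gaussian with variance proxy $1/N$. Its expected maximum over $2^M$ hypotheses is at most $\sqrt{2M\ln2/N}$. Risk at most $1/4$ therefore forces $M\ge N/6=2^{d-\lambda}/6$.

For the last assertion, take $T=\lfloor n^{c\log n}\rfloor$. Then $\lambda=O(c^{1/3}\log n)$. For small enough $c>0$, condition \eqref{eq:range} holds and $2^{8\lambda}\le n^{\varepsilon/2}$. The same three lower bounds then apply.
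\end{proof}

\subsubsection{The estimator of Remark~\ref{rem:scope}}
Suppose that a depth-$d$ tree is not constant on a subcube of codimension at most $d$. Then, for each label, a random example lies in the subcube and has that label with probability at least $4^{-d}$. Constancy can thus be tested with error $n^{-3d}$ from $O(4^dd\log n)$ fresh examples, by recording which labels occur.

Now search for a tree depth first, in the manner of~\cite{EH}. If the function is not constant on the current subcube and some depth remains, try each variable as the root and recurse on both halves. The search makes at most $(2n)^{d+1}$ tests. It stores only the current partial tree, which takes $O(2^d\log n)$ bits.

\begin{thebibliography}{99}
\bibitem{EVG} A.~R. Esposito, A.~Vandenbroucque and M.~Gastpar, ``Lower bounds on the Bayesian risk via information measures,'' arXiv:2303.12497, 2023.
\bibitem{LTWY} X.~Lyu, A.~Tal, H.~Wu and J.~Yang, ``Tight time-space lower bounds for constant-pass learning,'' \emph{FOCS}, 2023. arXiv:2310.08070.
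\bibitem{Shamir} O.~Shamir, ``Fundamental limits of online and distributed algorithms for statistical learning and estimation,'' \emph{NeurIPS}, 2014.
\bibitem{SVW} J.~Steinhardt, G.~Valiant and S.~Wager, ``Memory, communication, and statistical queries,'' \emph{COLT}, 2016.
\bibitem{Raz16} R.~Raz, ``Fast learning requires good memory: A time-space lower bound for parity learning,'' \emph{FOCS}, 2016.
\bibitem{KRT} G.~Kol, R.~Raz and A.~Tal, ``Time-space hardness of learning sparse parities,'' \emph{STOC}, 2017.
\bibitem{Raz17} R.~Raz, ``A time-space lower bound for a large class of learning problems,'' \emph{FOCS}, 2017.
\bibitem{GRT} S.~Garg, R.~Raz and A.~Tal, ``Extractor-based time-space lower bounds for learning,'' \emph{STOC}, 2018. arXiv:1708.02639.
\bibitem{GKLR} S.~Garg, P.~K. Kothari, P.~Liu and R.~Raz, ``Memory-sample lower bounds for learning parity with noise,'' \emph{APPROX/RANDOM}, 2021. arXiv:2107.02320.
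\bibitem{BBS} G.~Brown, M.~Bun and A.~Smith, ``Strong memory lower bounds for learning natural models,'' \emph{COLT}, 2022.
\bibitem{GLM} A.~Gonen, S.~Lovett and M.~Moshkovitz, ``Towards a combinatorial characterization of bounded-memory learning,'' \emph{NeurIPS}, 2020.
\bibitem{GKR} S.~Garg, P.~K. Kothari and R.~Raz, ``Time-space tradeoffs for distinguishing distributions and applications to security of Goldreich's PRG,'' \emph{APPROX/RANDOM}, 2020.
\bibitem{BFJKMR} A.~Blum, M.~Furst, J.~Jackson, M.~Kearns, Y.~Mansour and S.~Rudich, ``Weakly learning DNF and characterizing statistical query learning using Fourier analysis,'' \emph{STOC}, 1994.
\bibitem{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman, ``Rectangles are nonnegative juntas,'' \emph{SIAM Journal on Computing}, vol.~45, 2016.
\bibitem{CDGS} S.~Coretti, Y.~Dodis, S.~Guo and J.~Steinberger, ``Random oracles and non-uniformity,'' \emph{EUROCRYPT}, 2018.
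\bibitem{BHK} L.~Beretta, N.~Harms and C.~Koch, ``Feature selection and junta testing are statistically equivalent,'' preprint, 2025.
\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{EH} A.~Ehrenfeucht and D.~Haussler, ``Learning decision trees from random examples,'' \emph{Information and Computation}, vol.~82, 1989.
\end{thebibliography}
\end{document}
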